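\documentclass[11pt,oneside]{amsart}
\usepackage{fullpage,amssymb}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{maintheorem}{Theorem}

\def\Z{\mathbb{Z}}
\def\Q{\mathbb{Q}}
\def\C{\mathcal{C}}
\def\F{\mathcal{F}}
\def\G{\mathcal{G}}
\def\A{\mathcal{A}}
\def\K{\mathcal{K}}
\def\N{\mathcal{N}}
\def\cO{\mathcal{O}}
\def\cL{\mathcal{L}}
\def\q{\mathfrak{q}}
\def\bp{\mathbf{p}}
\def\Bl{B\ell}
\def\Hom{\operatorname{Hom}}
\def\res{\operatorname{res}}

\begin{document}
\title[Two-torsion summands at half-integer levels]{Two-torsion summands at the half-integer levels of the grope and solvable filtrations}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $\{\G_h\}$ and $\{\F_h\}$ be the grope and solvable filtrations of the knot concordance group. For every integer $n\ge1$ we construct negatively amphichiral knots that generate a $\Z_2^\infty$ direct summand of $\G_{n+2.5}/\G_{n+3}$, of $\F_{n.5}/\F_{n+1}$, and of the concordance group itself. We also extend Jang's theorem that $\G_h/\G_{h+0.5}$ contains $\Z_2^\infty$ from the integers $h\ge4$ to all $h\in\frac12\Z$ with $h\ge3$. The main obstruction is a triple cup product with coefficients in injective modules over solvable group rings.
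\end{abstract}

\maketitle

\section{Introduction}

Let $\C$ be the topological concordance group of oriented knots in $S^3$. The inverse of the class of $K$ is represented by the reversed mirror image $-K$. Thus a \emph{negatively amphichiral} knot, meaning one with $K$ isotopic to $-K$, has order at most two.

Cochran, Orr and Teichner \cite{COT} gave two descending filtrations of $\C$, indexed by half integers. The subgroup $\G_h$ consists of the classes of knots that bound a symmetric grope of height $h$ in $D^4$. The subgroup $\F_h$ consists of the classes of $(h)$-solvable knots, whose zero surgeries bound $4$-manifolds called $(h)$-solutions. We use the definitions in \cite[Sections 7 and 8]{COT}. By \cite[Theorem 8.11]{COT}, $\G_{h+2}\le\F_h$.

Much is known about the graded quotients that start at an integer. For $n\ge2$, both $\F_n/\F_{n.5}$ and $\G_{n+2}/\G_{n+2.5}$ have infinite rank \cite{CHL09,Horn}. As for torsion, Livingston's examples \cite{Liv} give a subgroup $\Z_2^\infty$ of $\F_1/\F_{1.5}$, and Cochran, Harvey and Leidy \cite{CHL11} found one in $\F_n/\F_{n.5}$ for each $n\ge2$. Using Cha's amenable signature theorem \cite{Cha}, Jang \cite{Jang} proved that $\G_h/\G_{h+0.5}$ contains $\Z_2^\infty$ for every integer $h\ge4$.

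The signature obstructions behind these results vanish already on $\F_{n.5}$, and they do not separate it from $\F_{n+1}$. For $n=0$, Davis, Martin, Otto and Park \cite{DMOP} showed that genus one knots in $\F_{0.5}$ lie in $\F_1$, while Park and Powell \cite{PP} obstructed a ribbon version of $(1)$-solvability. We know of no earlier example of torsion in $\F_{n.5}/\F_{n+1}$ or $\G_{n.5}/\G_{n+1}$. Our main result gives infinitely many, and shows that they split off.

\begin{maintheorem}\label{thm:A}
For every integer $n\ge1$ there are negatively amphichiral knots $K_1,K_2,\dots$, each bounding a grope of height $n+2.5$ in $D^4$, and a homomorphism $\C\to\Z_2^\infty$ that vanishes on $\F_{n+1}$ and sends $K_i$ to the $i$-th basis vector. Consequently the $K_i$ generate a direct summand isomorphic to $\Z_2^\infty$ in each of
\[
\G_{n+2.5}/\G_{n+3},\qquad \F_{n.5}/\F_{n+1},\qquad \C .
\]
\end{maintheorem}

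Together with Jang's theorem and a short Casson--Gordon argument for $h=3$, this covers every level from three on.

\begin{maintheorem}\label{thm:B}
For every $h\in\frac12\Z$ with $h\ge3$, there are negatively amphichiral knots that generate a subgroup $\Z_2^\infty$ of $\G_h/\G_{h+0.5}$. This subgroup injects into $\F_{h-2}/\F_{h-1.5}$.
\end{maintheorem}

The quotients with $h\le2$ are classical (see \cite[Section 1]{Jang}). We make no claim about the one remaining quotient $\G_{2.5}/\G_3$. The gropes in Theorem~\ref{thm:A} are smooth, so that theorem also holds for the smooth concordance group. It holds for the Whitney tower filtration as well, whose term of height $h+2$ lies between $\G_{h+2}$ and $\F_h$ \cite{COT,Sch}. The knots depend on large primes, and we do not give an effective bound for these primes.

\subsubsection*{The obstruction used: triple cup products}
A product of three degree one classes on a closed $3$-manifold vanishes if the classes extend over a bounding $4$-manifold. The fundamental class obstruction of Park and Powell \cite{PP}, versions of which they attribute to Cochran, Harvey, Orr and Teichner, rests on the same principle. It requires the Alexander module of the knot to surject onto that of the $4$-manifold. For a general solution the latter module can be much larger, and classes need not extend.

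We avoid this difficulty by using \emph{injective} coefficient modules, built from Laurent series in the manner of Malcev, Neumann and Novikov. Two series that run in opposite directions overlap in finitely many terms, and this allows a residue in three variables to define an invariant trilinear form. The resulting obstruction shows that an $(n+1)$-solution for a sum of copies of one of our knots must match the copies in pairs. The splitting in Theorem~\ref{thm:A} follows from this by a counting argument.

The symmetric iterated infection that we start from, and the use of Blanchfield forms to follow its axes, come from \cite{Liv,CHL09,CHL11,Jang}. Our way of computing the effect of a Borromean surgery on cup products is that of Massuyeau \cite{Mas}.

\medskip
Section~\ref{sec:prelim} collects facts on Blanchfield forms and claspers. The knots are constructed in Section~\ref{sec:construction}, and the coefficient modules in Section~\ref{sec:modules}. Theorems~\ref{thm:A} and~\ref{thm:B} are proved in Sections~\ref{sec:A} and~\ref{sec:B}.

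\section{Preliminaries on Blanchfield forms and claspers}\label{sec:prelim}

We write $X(K)$ for the exterior of a knot $K$, $M(K)$ for its zero surgery, and $\A(K)$ for its Alexander module over $\Q[t^{\pm1}]$. All modules are left modules. An integer $n\ge1$ is fixed until Section~\ref{sec:B}.

\subsection{Blanchfield forms}
Let $\Gamma$ be a poly-torsion-free-abelian (PTFA) group. Then $R=\Q\Gamma$ is an Ore domain, with skew field of fractions $\K$. For a space $X$ with a homomorphism $\phi\colon\pi_1(X)\to\Gamma$, the module $H_*(X;R)$ is the rational homology of the $\Gamma$-cover. If $M=M(K)$ and $\phi$ is nontrivial, then $H_*(M;\K)=0$ \cite[Section 2]{COT}, and $H_1(M;R)$ carries the Blanchfield form \cite{COT,Leidy}
\[
\Bl(x,y)=r^{-1}\sum_{g\in\Gamma}(c\cdot gy)\,g\ \in\ \K/R,\qquad\text{where } 0\neq r\in R,\quad rx=\partial c .
\]
It satisfies $\Bl(rx,sy)=r\,\Bl(x,y)\,\bar s$. For $\Gamma=\Z$ it is the classical nonsingular form $\Bl_K$ on $\A(K)$. A submodule $P$ is \emph{isotropic} if $\Bl(P,P)=0$.

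\begin{theorem}[{\cite[Theorem 6.3]{CHL09}}]\label{thm:isotropic}
Let $W$ be an $(n+1)$-solution for $K$, and let $\pi_1(W)\to\Gamma$ be a nontrivial homomorphism to a PTFA group with $\Gamma^{(n+1)}=1$. Then the kernel of $H_1(M(K);R)\to H_1(W;R)$ is isotropic.
\end{theorem}

The next lemma is a form of Leidy's satellite formula \cite{Leidy}.

\begin{lemma}\label{lem:satellite}
Suppose that $M=M(K)$ contains disjoint knot exteriors $X(J_s)$, and that $\phi(\pi_1X(J_s))$ is generated by the image $b_s\ne1$ of the meridian.
\begin{enumerate}
\item For $x,y\in\A(J_s)$, the value $\Bl(x,y)$ in $M$ is $\Bl_{J_s}(x,y)$ with $t$ replaced by $b_s$. Also $\Bl(x,z)=0$ for every cycle $z$ lying over the complement of $X(J_s)$.
\item Let $M_0$ be obtained by replacing each $X(J_s)$ with the exterior of the unknot. Then $\phi$ induces a homomorphism on $\pi_1(M_0)$, and
\[
H_1(M;R)=H_1(M_0;R)\oplus\bigoplus_s R\otimes_{\Q[b_s^{\pm1}]}\A(J_s).
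\]
Cycles lying over the complement of $X(J_s)$ have zero component in the $s$-th summand.
\end{enumerate}
\end{lemma}

\begin{proof}
The preimage of $X(J_s)$ in the $\Gamma$-cover is a union of infinite cyclic covers. The cycle $\Delta_{J_s}(b_s)x$ bounds in one of them, which gives (1). The module $H_1(\partial X(J_s);R)$ is generated by a lift of the longitude, so it maps to zero in $H_1(X(J_s);R)$. The corresponding map on $H_0$ is an isomorphism. The same holds for the unknot, so (2) follows by comparing Mayer--Vietoris sequences.
\end{proof}

The following uniform bound will play the role that the Cheeger--Gromov bound plays for signatures.

\begin{lemma}\label{lem:bound}
Let $L$ be a knot with meridian $\mu$. There is a constant $C$ with the following property. Suppose $\Gamma$ has a normal series of length $n+1$ with torsion-free abelian quotients, and let $\pi_1X(L)\to\Gamma$ be any homomorphism. Then $H_1(X(L),\mu;\Q\Gamma)$ has a generating set each member of which is annihilated by a nonzero element of $\Z\Gamma$ with coefficients of absolute value at most $C$.
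\end{lemma}

\begin{proof}
Put $G=\pi_1X(L)$, and fix a finite cell structure with one vertex and with $\mu$ as a subcomplex. Consider all chains $G=G_0\ge\dots\ge G_{n+1}$ of normal subgroups with torsion-free abelian quotients. They form a closed, hence compact, subset of $(\{0,1\}^G)^{n+1}$.

Given a chain, put $\bar G=G/G_{n+1}$. Since $H_*(X(L),\mu;\Z)=0$, the module $H_1(X(L),\mu;\Z\bar G)$ is torsion \cite[Proposition 2.10]{COT}. So for each $1$-cell $e$ there are $r_e\in\Z G$ and a $2$-chain $c_e$ over $\Z G$ such that, over $\Z\bar G$, we have $r_e\ne0$ and $r_ee=\partial c_e$ as relative chains. These conditions depend only on whether finitely many elements belong to $G_{n+1}$. Hence the same $r_e$ and $c_e$ work for all nearby chains, and by compactness finitely many choices serve for all chains. Let $C$ be the largest $\ell^1$-norm of the $r_e$ that occur, and apply this to the chain pulled back from $\Gamma$.
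\end{proof}

\subsection{Claspers}
We use surgery on tree claspers \cite{Hab,ConT}, whose leaves may be knotted and linked arbitrarily. Three standard facts are needed.

\begin{enumerate}
\item[(C1)] Suppose one leaf of a tree clasper in $X(K)$, the \emph{root}, is a zero framed meridian whose disk meets neither the rest of the clasper nor $K$, except for one point of $K$. Surgery then gives a knot in $S^3$ that cobounds with $K$ an embedded grope of the same rooted tree type \cite[Theorem 4]{ConT}. This grope can be pushed into $S^3\times[0,1]$ with one knot at each end.
\item[(C2)] Choose a trivalent vertex of a tree clasper. Surgery on the clasper is equivalent, within its regular neighborhood, to surgery on a $Y$-clasper. The three leaves of the $Y$-clasper represent the iterated commutators of leaves described by the three branches at that vertex. To see this, cut the inner edges into Hopf linked pairs of leaves and perform the other surgeries first, starting at the ends of the tree \cite{Hab,ConT,CST}.
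\item[(C3)] Surgery on a $Y$-clasper, or \emph{Borromean surgery}, replaces a genus three handlebody $H$ by another handlebody $H'$. The maps from $H_1(\partial H)$ to $H_1(H)$ and $H_1(H')$ have the same kernel. The union $H\cup_\partial H'$ is a $3$-torus, and the three leaves form a basis of its fundamental group \cite{Mat}, \cite[Section 3.2]{Mas}.
\end{enumerate}

Suppose $M'=M(K')$ is obtained from $M=M(K)$ by Borromean surgeries on disjoint handlebodies $H_s$ whose leaves lie in $\pi_1(M)^{(n+1)}$. Let $W$ be an $(n+1)$-solution for $K'$. Form the space
\[
Z=W\cup\bigcup_sH_s
\]
by attaching each $H_s$ along $\partial H_s\subset M'$. It contains $M$ and the $3$-tori $T_s=H_s\cup H_s'$. Since $M'$ bounds $W$,
\begin{equation}\label{eq:class}
[M]=\sum_s\pm[T_s]\quad\text{in }H_3(Z).
\end{equation}
Let $\pi_r^{(k)}$ be the rational derived series of $\pi=\pi_1(Z)$, and put
\[
\Gamma_k=\pi/\pi_r^{(k+1)},\qquad A_k=\pi_r^{(k)}/\pi_r^{(k+1)},\qquad
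P_k=\ker\{H_1(M;\Q\Gamma_k)\to H_1(Z;\Q\Gamma_k)\}.
\]

\begin{lemma}\label{lem:transfer}
The group $\Gamma_0$ is infinite cyclic, generated by the meridian. For $0\le k\le n$, cycles outside the handlebodies define an isometry $H_1(M;\Q\Gamma_k)\cong H_1(M';\Q\Gamma_k)$. It carries $P_k$ to the kernel of the map to $H_1(W;\Q\Gamma_k)$. In particular $P_k$ is isotropic.
\end{lemma}

\begin{proof}
The leaves are trivial in $\Gamma_k$, so the cover is trivial over each $T_s$. By (C3), the first homology of $M\cap M'$ surjects onto those of $M$ and $M'$ with the same kernel. A $2$-chain in the cover of $M$ with boundary outside the handlebodies can be altered inside them to give a $2$-chain in the cover of $M'$ with the same boundary. Hence the Blanchfield forms agree.

The space $Z$ is obtained from $W$ by attaching $3$-cells, and $2$-cells along curves that are null-homologous in the $H_s'$. So $H_1(W;\Q\Gamma_k)\cong H_1(Z;\Q\Gamma_k)$. The same arguments apply with integer coefficients, which identifies $\Gamma_0$. The last assertion follows from Theorem~\ref{thm:isotropic}.
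\end{proof}

The first paragraph of the proof also shows that Borromean surgery with null-homologous leaves preserves the classical Blanchfield form of a knot.

\section{Construction of knots bounding gropes}\label{sec:construction}

\subsection{Infection axes}
Infection along an unknotted \emph{axis} $\eta$ by a knot $J$ replaces a tubular neighborhood of $\eta$ with $X(J)$, so that the meridian of $J$ becomes the zero framed longitude of $\eta$. Infection by slice knots along an unlink preserves the concordance class. Infection along null-homologous axes preserves the classical Blanchfield form.

Every class in the integral Alexander module of a knot is represented by a commutator of two meridians. Indeed, for $g$ in the commutator subgroup, $[\mu,g\mu g^{-1}]$ represents $-(1-t)^2[g]$, and $1-t$ acts invertibly. To realize such a commutator, extend two small meridian disks by thin fingers until their boundaries touch, and plumb untwisted annuli along the two boundaries. The boundary of the resulting punctured torus is unknotted in a ball neighborhood of the disks.

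All our axes will be of this kind. The balls are neighborhoods of arcs, so we may take them disjoint. The axes then form an unlink, and the longitude of each is a commutator of two meridians in the complement of the knot and all the axes.

\subsection{An iterated infection}
Let $E$ be the figure eight knot. There is an orientation reversing involution $\tau$ of $S^3$ that reverses $E$ and whose two fixed points lie on $E$. It acts freely on $X(E)$ and preserves the homology class of the meridian. The module $\A(E)=\Q[t^{\pm1}]/(\Delta)$, where $\Delta=t^2-3t+1$, is simple. Hence
\begin{equation}\label{eq:aniso}
\Bl_E(\tau x,\tau x)=-\Bl_E(x,x)\ne0\qquad\text{for }0\neq x\in\A(E).
\end{equation}

Let $S_0=E$, and let $S_k$ be the ribbon knot $E\#E$ for $1\le k\le n-1$. Let $\A_k\subset\A(S_k)$ be the Alexander module of the first copy of $E$, so $\dim_\Q\A_k=2$. Fix the following based axes.
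\begin{itemize}
\item For $0\le k\le n-2$, an axis $\eta_k\subset X(S_k)$ representing a nonzero element of $\A_k$.
\item Axes $\xi_1,\xi_2,\xi_3\subset X(S_{n-1})$ representing elements of $\A_{n-1}$, any two of which are linearly independent over $\Q$.
\end{itemize}
By general position, we take the balls used for $S_0$ disjoint from all their images under $\tau$.

For a prime $p$, let $J_p$ be a ribbon knot with Seifert matrix $\left(\begin{smallmatrix}0&p\\p-1&0\end{smallmatrix}\right)$. Let $\bp=(p_1,p_2,p_3)$ be a triple of distinct primes. Infect $S_{n-1}$ along the $\xi_i$ by the $J_{p_i}$. Use the result to infect $S_{n-2}$ along $\eta_{n-2}$, and continue outward. When $S_0$ is infected, glue in a mirror copy of each inserted exterior along the $\tau$-image of its axis, so that $\tau$ extends.

Call the resulting knot $E^1_\bp$. It is concordant to $E$. Let $E^0$ be the knot obtained in the same way with unknots in place of the $J_{p_i}$; it does not depend on $\bp$. If $Y_k$ denotes the exterior of the infected $S_k$, then
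\[
X(E^1_\bp)=Y_0\supset Y_1\supset\dots\supset Y_{n-1}\supset X(J_{p_1})\sqcup X(J_{p_2})\sqcup X(J_{p_3}).
\]
We call this family of submanifolds a \emph{nest}. Its image under $\tau$ is a second nest in $Y_0$. The base paths of the axes give base paths for the members of a nest. Since a knot group is normally generated by a meridian, $\pi_1(Y_k)$ maps into $\pi_1(Y_0)^{(k)}$ and $\pi_1X(J_{p_i})$ maps into $\pi_1(Y_0)^{(n)}$.

Put $\lambda_i=p_i/(p_i-1)$. The module $\A(J_{p_i})$ is the sum of two lines, on which $t$ acts by $\lambda_i$ and $\lambda_i^{-1}$. Choose a commutator $\gamma_i$ of two meridians of $J_{p_i}$ whose components $v_i^+,v_i^-$ in these lines are both nonzero. Sesquilinearity and nonsingularity give
\begin{equation}\label{eq:hyperbolic}
\Bl(v_i^+,v_i^+)=0,\qquad \Bl(v_i^+,v_i^-)=\frac{c_i}{t-\lambda_i}\quad\text{with }c_i\in\Q^\times.
\end{equation}

\subsection{A symmetric pair of claspers}
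Say that every element of a group has \emph{depth} $0$, and that a commutator of two elements of depth $k$ has depth $k+1$. Having depth $k$ is preserved by conjugation and inversion. By the choice of axes, the meridian of $Y_k$ has depth $k$ in $\pi_1(Y_0)$, each $\xi_i$ has depth $n$, and each $\gamma_i$ has depth $n+1$.

Let $\mu$ be the meridian of $E^1_\bp$. By (C2), we can choose a tree clasper $\mathcal T\subset Y_0$ that is equivalent to a $Y$-clasper with based leaves
\begin{equation}\label{eq:leaves}
\gamma_1,\qquad\gamma_2,\qquad[\mu,\gamma_3].
\end{equation}
Here each $\gamma_i$ is produced by a symmetric binary branch of height $n+1$, and $\mu$ is produced by a single leaf, which we take to be a root as in (C1). Only homotopy classes of the edges and the other leaves are prescribed. So we may assume that $\mathcal T$ and its root disk are disjoint from their images under $\tau$.

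Perform the surgery on $\mathcal T$ together with its image under $\tau$. Call the resulting knot $E^2_\bp$, and put $K_\bp=E^2_\bp\#E$.

\begin{proposition}\label{prop:knots}
The knots $E^2_\bp$ and $K_\bp$ are negatively amphichiral, and $K_\bp$ bounds a grope of height $n+2.5$ in $D^4$. The Blanchfield form of $E^2_\bp$ is isometric to that of $E$.
\end{proposition}

\begin{proof}
The involution $\tau$ extends over the surgeries, which gives the first assertion. Seen from its root, $\mathcal T$ has the tree type of $[[\gamma_1,\gamma_2],\gamma_3]$. Its two main branches are symmetric of heights $n+2$ and $n+1$, so this is the type of a grope of height $n+2.5$. By (C1) and its mirror image, $K_\bp$ cobounds a grope of that height with the slice knot $E^1_\bp\#E$. The last assertion holds because the axes and the leaves \eqref{eq:leaves} are null-homologous.
\end{proof}

\section{Injective modules and a triple residue}\label{sec:modules}

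In this section $\Gamma$ is a countable group, $A$ is a torsion-free abelian normal subgroup with $\Gamma/A$ PTFA, and $R=\Q\Gamma$. Let $F$ be the fraction field of $\Q A$. The letter $\lambda$ always denotes a number $(p/(p-1))^{\pm1}$ with $p$ prime. Fix an ordering of the abelian group $A$.

\begin{lemma}\label{lem:primes}
Let $1\ne a\in A$ and $\lambda=(p/(p-1))^{\pm1}$.
\begin{enumerate}
\item The ideal $\q=(a-\lambda)$ of $\Q A$ is prime.
\item If $b\in A$, $\lambda'=(p'/(p'-1))^{\pm1}$ with $p'$ prime, and $b-\lambda'\in\q$, then $(b,\lambda')$ is $(a,\lambda)$ or $(a^{-1},\lambda^{-1})$.
\item Suppose $0\ne c\in\Z A$ is divisible in $\Q A$ by a product of $k$ elements $b_j-\lambda$ with $1\ne b_j\in A$. Then $p^k$ divides the product of the highest and lowest coefficients of $c$.
\end{enumerate}
\end{lemma}

\begin{proof}
We may assume that $A$ is finitely generated. Then $a$ is a power of a basis element, and $t^m-\lambda$ is irreducible for all $m\ge1$ by Eisenstein's criterion. This proves (1). Coset representatives of $\langle a\rangle$ form a $\Q$-basis of $\Q A/\q$. So in (2) we have $b=a^k$ and $\lambda'=\lambda^k$, and the $p'$-adic valuation gives $k=\pm1$. Statement (3) follows from Gauss's lemma, since the product of the two extreme coefficients is multiplicative.
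\end{proof}

By (1) and (3), the localization $\cO=(\Q A)_\q$ is a discrete valuation ring. The module $D=F/\cO$ is injective over $\cO$, and hence over $\Q A$.

\subsection{Modules of Laurent series}
Choose a well-ordered ascending series $\{G_\alpha\}$ from $A$ to $\Gamma$, with unions at limit ordinals, such that $G_\alpha\lhd G_{\alpha+1}$ and $G_{\alpha+1}/G_\alpha$ is identified with a nonzero subgroup of $\Q$. One obtains it by refining each torsion-free abelian factor one rank at a time. Call $g\in G_{\alpha+1}\setminus G_\alpha$ positive if its image in $\Q$ is positive, and set $Ag<Ah$ if $hg^{-1}$ is positive. This is a right invariant total order on $\Gamma/A$. Negating all the identifications reverses it, so what follows applies to the reverse order too.

\emph{Assume that the centralizer of $a$ in $\Gamma$ is $A$.} By Lemma~\ref{lem:primes}(2), the primes $g^{-1}\q g$ are distinct for distinct cosets $Ag$. By Lemma~\ref{lem:primes}(3), a nonzero element of $\Q A$ lies in only finitely many of them.

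Let $\N$ be the set of functions $f\colon\Gamma\to D$ that satisfy $f(bg)=bf(g)$ for $b\in A$ and have well-ordered support in $\Gamma/A$. It is an $R$-module under $(hf)(g)=f(gh)$. It is also an $\cO$-module by multiplication of values, and the two actions commute. For $d\in D$, let $\delta(d)\in\N$ be the function supported on $A$ with value $d$ at $1$. The map $\delta$ is $\Q A$-linear.

\begin{lemma}\label{lem:kernel}
Let $r=\sum_jr_jh_j\ne0$, where $0\ne r_j\in\Q A$ and the $h_j$ lie in distinct cosets of $A$. The kernel of $r$ on $\N$ has finite length over $\cO$. It is zero if no conjugate of any $r_j$ lies in $\q$.
\end{lemma}

\begin{proof}
We have $(rf)(g)=\sum_j(gr_jg^{-1})f(gh_j)$. Suppose $rf=0$ and $Ag_0$ is the least element of the support of $f$. Choose $j$ so that $Ag_0h_j^{-1}$ is least, and put $g=g_0h_j^{-1}$. Then $Agh_i<Ag_0$ for $i\ne j$, so
\[
(gr_jg^{-1})f(g_0)=0 .
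\]
In particular $gr_jg^{-1}\in\q$. This leaves finitely many possibilities for $Ag_0$, and for each of them it confines $f(g_0)$ to a submodule of $D$ of finite length. Filtering the kernel by the least element of the support proves both claims.
\end{proof}

\begin{proposition}\label{prop:injective}
There is an injective $R$-submodule $N\subset\N$ that contains $\delta(D)$.
\end{proposition}

\begin{proof}
We construct increasing $\cO$-submodules $N_\alpha\subset\N$, where $N_\alpha$ is supported in $G_\alpha$ and is an injective $\Q G_\alpha$-module. Start with $\delta(D)$. Two steps are needed, and both use Baer's criterion.

\emph{Directed unions.} Let $G=\bigcup H_i$ and $I=\bigcup I_i\subset\N$ be directed unions, where each $I_i$ is an $\cO$-submodule that is injective over $\Q H_i$. Let $J\ne0$ be a left ideal of $\Q G$ and $\Phi\colon J\to I$ a homomorphism. For a finite set $B\subset J$, the equations $xf=\Phi(x)$, $x\in B$, have a solution $f$ in some $I_i$. Their solutions in $I$ form a coset of the common kernel of $B$. By Lemma~\ref{lem:kernel} we can choose $B$ so that this kernel has minimal finite length. Enlarging $B$ then does not change the solutions, so any solution works for all $x\in J$. Thus $I$ is injective over $\Q G$.

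\emph{Infinite cyclic extensions.} Put $H=G_\alpha$ and $I=N_\alpha$. Let $t\in G_{\alpha+1}\setminus H$ be positive and $G=\langle H,t\rangle$. For a function $f$ supported in $G$, define $f_k$ on $H$ by $f_k(h)=f(ht^k)$. Let $I((t))\subset\N$ consist of those $f$ with $f_k\in I$ for all $k$ and $f_k=0$ for $k\ll0$. We claim that it is injective over $\Q G=\bigoplus_k\Q H\,t^k$.

Let $J\ne0$ be a left ideal and $\Phi\colon J\to I((t))$ a homomorphism. The map $\varphi(x)=\Phi(x)_0$ is $H$-linear, and $\Phi(x)_k=\varphi(t^kx)$. Write $J[k,m]$ for the set of elements of $J$ whose $t$-degrees lie in $[k,m]$. Choose $0\ne r=r_0+\dots+r_dt^d\in J$ with $d$ minimal, so $r_0\neq0$. There is $k_0$ such that, for all $k\le k_0$,
\[
\varphi(t^kr)=0\qquad\text{and}\qquad t^kr_0t^{-k}\text{ acts injectively on }I .
\]
The first condition holds because $\Phi(r)\in I((t))$. If the second fails for some $k$, then $r_0$ kills a nonzero element of $\N$ supported in $Ht^k$. By Lemma~\ref{lem:kernel}, this happens for only finitely many $k$.

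Put $m=k_0+d$. We show by downward induction on $k$ that $\varphi$ vanishes on $J[k,m]$. For $k>k_0$ this module is zero by the minimality of $d$. For $k\le k_0$, the inductive hypothesis shows that $\varphi(x)$ depends only on the coefficient $x_k\in\Q H$ of $t^k$ in $x\in J[k,m]$. Since $I$ is injective, $\varphi(x)=x_kv$ for a fixed $v\in I$. Taking $x=t^kr$ gives $v=0$.

Therefore $\varphi$ extends to an $H$-linear map $\tilde\varphi\colon\Q G\to I$ that vanishes in all degrees $\le m$. The element $f\in I((t))$ with $f_k=\tilde\varphi(t^k)$ satisfies $xf=\Phi(x)$ for $x\in J$. This proves the claim.

Now let $N_{\alpha+1}$ be the union of the modules $N_\alpha((t))$ over all positive $t\in G_{\alpha+1}\setminus G_\alpha$. This union is directed because $G_{\alpha+1}/G_\alpha$ is locally cyclic. At limit ordinals take unions as well.
\end{proof}

We denote this module by $N(a,\lambda)$.

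\subsection{The trilinear form}

\begin{proposition}\label{prop:residue}
Let $a_1,a_2,a_3\in A$ have centralizer $A$, and suppose any two of them are linearly independent. Let $N_i=N(a_i,\lambda_i)$, formed with the given order for $i=1,3$ and with the reverse order for $i=2$. Put $e_i=\delta(1/(a_i-\lambda_i))\in N_i$. There are a field $\Bbbk\supset\Q$ and a $\Gamma$-invariant $\Q$-trilinear map $\Theta\colon N_1\times N_2\times N_3\to\Bbbk$ with
\[
\Theta(e_1,e_2,e_3)=1,\qquad\Theta(e_1,e_2,ge_3)=0\quad\text{for }g\notin A .
\]
\end{proposition}

\begin{proof}
Write $V=A\otimes\Q$ additively. Let $B$ be the quotient of $V^3$ by the diagonal, and let $\iota_i\colon V\to B$ be induced by the $i$-th inclusion. Pairwise independence of the $a_i$ shows that the three vectors $\iota_i(a_i)$ are independent. It also shows that their span $B_0$ satisfies
\begin{equation}\label{eq:span}
\iota_i^{-1}(B_0)=\Q a_i .
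\end{equation}
For instance, if $(v,0,0)=(q_1a_1+w,\,q_2a_2+w,\,q_3a_3+w)$, then $q_2a_2=q_3a_3$, so $q_2=q_3=0$ and $w=0$.

Choose linear functionals $l_j$ on $B$ with $l_j(\iota_i(a_i))=\delta_{ij}$. Let $\Bbbk$ be the fraction field of the group ring $\mathbb R[B/B_0]$. Using binomial series and positive real roots, define a homomorphism
\[
\theta\colon B\to\Bbbk[[s_1,s_2,s_3]]^\times,\qquad\theta(b)=[b]\prod_{j=1}^3(\lambda_j+s_j)^{l_j(b)} .
\]
Let $\theta_i\colon\Q A\to\Bbbk[[s_1,s_2,s_3]]$ be the ring homomorphism induced by $\theta\iota_i$. Then $\theta_i(a_i-\lambda_i)=s_i$, and $\theta_1(b)\theta_2(b)\theta_3(b)=1$ for $b\in A$.

We claim that $\theta_i(c)$ has zero constant term only if $c\in(a_i-\lambda_i)$. By \eqref{eq:span}, distinct cosets of $A\cap\Q a_i$ map to distinct elements of $B/B_0$. So it suffices to treat a Laurent polynomial $c$ in an element $b$ with $b^m=a_i$. The constant term is then $c(\lambda_i^{1/m})$, and the claim follows from the irreducibility of $t^m-\lambda_i$.

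Hence $\theta_i$ extends to the local ring $\cO_i$, and then to a map $F\to\Bbbk[[s_1,s_2,s_3]][s_i^{-1}]$. For $d_1,d_2,d_3\in F$, let $\res(d_1,d_2,d_3)$ be the coefficient of $(s_1s_2s_3)^{-1}$ in $\theta_1(d_1)\theta_2(d_2)\theta_3(d_3)$. It vanishes if some $d_i$ lies in $\cO_i$, and it is invariant under the diagonal action of $A$. Set
\[
\Theta(f_1,f_2,f_3)=\sum_{Ag\in\Gamma/A}\res\bigl(f_1(g),f_2(g),f_3(g)\bigr).
\]
The sum is finite, since a set that is well-ordered in both directions is finite. It is $\Gamma$-invariant, and the stated values follow from the definitions.
\end{proof}

\section{Proof of Theorem~\ref{thm:A}}\label{sec:A}

The main step is the following statement about arbitrarily long connected sums.

\begin{theorem}\label{thm:matching}
For each finite set $\cL$ of knots there is a constant $C$ such that the following holds whenever $p_1,p_2,p_3>C$. Let $K'$ be a connected sum of $m\ge1$ copies of $E^2_\bp$ and any number of copies of knots in $\cL$. Let $\A^1,\dots,\A^m\subset\A(K')$ be the Alexander modules of the copies of $E^2_\bp$. Let $W$ be an $(n+1)$-solution for $K'$, and let $P$ be the kernel of $\A(K')\to H_1(W;\Q[t^{\pm1}])$. Then for each $j$ there is exactly one $j'\ne j$ with $P\cap(\A^j\oplus\A^{j'})\ne0$.
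\end{theorem}

We call $j'$ the \emph{partner} of $j$.

\subsection{Proof of Theorem~\ref{thm:A} assuming Theorem~\ref{thm:matching}}
Define $K_r=K_{\bp(r)}$ inductively, with $\bp(r)$ large enough that Theorem~\ref{thm:matching} applies to $\cL=\{E,K_1,\dots,K_{r-1}\}$. We show that the $K_r$ are linearly independent in the $\Z_2$-vector space $\C/(2\C+\F_{n+1})$. Extending them to a basis then gives the required homomorphism. By Proposition~\ref{prop:knots}, it has a section with image in $\G_{n+2.5}\le\F_{n.5}$. Since $\G_{n+3}\le\F_{n+1}$, this gives all three splittings.

Let $K$ be a nonempty sum of distinct $K_i$, with largest index $r$. Suppose that $K\#L\#L$ has an $(n+1)$-solution $V$ for some knot $L$. Let
\[
Q\subset\A(K)\oplus\A(L)\oplus\A(L)
\]
be the kernel of the map to $H_1(V;\Q[t^{\pm1}])$. The exterior of $-K$ is that of $K$ with the opposite orientation and the same meridian. So we identify $\A(-K)=\A(K)$, and likewise for $L$. Then $-V$ is a solution for $-(K\#L\#L)$ with the same kernel $Q$.

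Choose an even number $m>4\dim_\Q\A(L)$. Glue the manifolds $(-1)^jV$, for $j=1,\dots,m$, successively along neighborhoods of meridians. This gives an $(n+1)$-solution for the sum of the knots $(-1)^j(K\#L\#L)$, with kernel $Q^m$.

Read the indices modulo $m$. The second copy of $\pm L$ in the $j$-th term and the first copy of $\mp L$ in the $(j+1)$-st term together bound the standard ribbon disk. Its exterior is $X(L)\times[0,1]$, and the induced map $\A(L)\oplus\A(L)\to\A(L)$ is addition. Use these $m$ disks to cancel all copies of $\pm L$, and attach the homology cobordism of zero surgeries given by the resulting concordance. We obtain an $(n+1)$-solution for the sum $K'$ of the knots $(-1)^jK$. By Mayer--Vietoris, its kernel is
\[
P=\{(x_j)\in\A(K)^m\mid\text{there are }s_j\in\A(L)\text{ with }(x_j,-s_{j-1},s_j)\in Q\text{ for all }j\in\Z/m\}.
\]

All summands of $K$ are negatively amphichiral, so Theorem~\ref{thm:matching} applies to $K'$ with $\bp=\bp(r)$. The submodule $P$ is invariant under the cyclic shift. Hence the partner of $j$ is $j+c$ for a constant $c\ne0$. Partnership is symmetric, so $c=m/2$.

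For $1\le j\le m/2$, choose a nonzero $z_j=y_j+y_j'\in P$ with $y_j\in\A^j$ and $y_j'\in\A^{j+m/2}$. Since $P$ is isotropic, \eqref{eq:aniso} shows that $y_j\ne0$. For each $z_j$ choose a sequence $(s_i)$ as in the description of $P$. As $m/2>2\dim_\Q\A(L)$, some nontrivial rational combination $\sum q_jz_j$ has a sequence with $s_0=s_{m/2}=0$. Replacing $s_i$ by zero for $m/2<i<m$ shows that $\sum q_jy_j\in P$. Pairing this element with $z_j$ gives $q_j\Bl(y_j,y_j)=0$. Thus every $q_j$ is zero, a contradiction.\qed

\subsection{Proof of Theorem~\ref{thm:matching} modulo the analysis of the axes}
By \eqref{eq:aniso} and isotropy, $P\cap\A^j=0$. As these modules are simple, a nonzero $P\cap(\A^j\oplus\A^{j'})$ projects onto $\A^j$. If $j$ had two partners, then $P$ would contain elements $x+x'$ and $x+x''$, with $0\neq x\in\A^j$ and with $x',x''$ in different summands. Their pairing would be $\Bl(x,x)\ne0$. So there is at most one partner.

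Let $C$ be the largest of the constants of Lemma~\ref{lem:bound} for the knots in $\cL\cup\{E^0\}$. We suppose that the index $1$ has no partner, and derive a contradiction.

Let $M$ and $M_0$ be the zero surgeries on the knots obtained from $K'$ by replacing the $m$ copies of $E^2_\bp$ with $E^1_\bp$ and $E^0$, respectively. Then $M(K')$ is obtained from $M$ by $2m$ Borromean surgeries with leaves in $\pi_1(M)^{(n+1)}$. Form $Z$, $\Gamma_k$, $A_k$ and $P_k$ as in Section~\ref{sec:prelim}. Lemma~\ref{lem:transfer} identifies $P_0$ with $P$.

The manifold $M$ contains $2m$ nests, one for each Borromean surgery. We distinguish the original nest in the first copy of $E^1_\bp$, and the symbols $Y_k$, $\xi_i$, $\gamma_i$, $v_i^\pm$ and $X(J_{p_i})$ now refer to it.

\begin{lemma}\label{lem:axes}
Let $0\le k\le n-1$. Let $\zeta$ be a null-homologous loop in $Y_k$ that represents a nonzero element of $\A_k$, and let $\zeta'$ be its copy in another nest. Their images $a,a'\in A_{k+1}$ have the following properties.
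\begin{enumerate}
\item Both $a$ and $a'$ are nontrivial.
\item If $g\in\Gamma_{k+1}$ and $gag^{-1}=a^{\pm1}$, then $g\in A_{k+1}$.
\item No conjugate of $a'$ in $\Gamma_{k+1}$ equals $a^{\pm1}$.
\end{enumerate}
\end{lemma}

The lemma is proved in the next subsection. Put $\Gamma=\Gamma_n$, $A=A_n$ and $R=\Q\Gamma$, and let $a_i\in A$ be the image of $\xi_i$. By (2), $a_i$ has centralizer $A$ and is not conjugate to $a_i^{-1}$. By (1), applied to the loops $\xi_i^u\xi_j^v$, any two of the $a_i$ are linearly independent.

Apply Lemma~\ref{lem:satellite} to the three innermost knot exteriors of every nest. It gives
\begin{equation}\label{eq:split}
H_1(M;R)=H_1(M_0;R)\oplus\bigoplus_{i=1}^3(U_i^+\oplus U_i^-)\oplus U',\qquad U_i^\pm=Rv_i^\pm\cong R/R(a_i-\lambda_i^{\pm1}).
\end{equation}
Here $U'$ is the sum of the modules $R/R(a_i'-\lambda_i^{\pm1})$ from the other nests.

\begin{lemma}\label{lem:projection}
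For each $i$, at least one of the projections onto $U_i^+$ and $U_i^-$ vanishes on $P_n$.
\end{lemma}

\begin{proof}
Drop the subscript $i$, and put $\q=(a-\lambda)$ and $N=N(a,\lambda)$. We first show that every homomorphism $H_1(M;R)\to N$ vanishes on all summands of \eqref{eq:split} except $U^+$.

Each of the other cyclic summands has the form $R/R(b-\lambda')$. No conjugate of $b-\lambda'$ lies in $\q$, by Lemma~\ref{lem:primes}(2), Lemma~\ref{lem:axes} and the distinctness of the three primes. So $b-\lambda'$ acts injectively on $N$ by Lemma~\ref{lem:kernel}, and the summand has no nonzero map to $N$.

The group $\pi_1(M_0)$ is generated by the groups of the connected summands, which share a meridian $\mu$. By Lemma~\ref{lem:bound}, $H_1(M_0,\mu;R)$ is therefore generated by elements killed by nonzero $r\in\Z\Gamma$ whose coefficients have absolute value less than $p$. Such an $r$ acts injectively on $N$, by Lemmas~\ref{lem:primes}(3) and~\ref{lem:kernel}. Thus $\Hom_R(H_1(M_0,\mu;R),N)=0$. Since $H_1(\mu;R)=0$, the module $H_1(M_0;R)$ embeds in $H_1(M_0,\mu;R)$. Injectivity of $N$ gives $\Hom_R(H_1(M_0;R),N)=0$, as claimed.

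Choose coset representatives $g$ for $A$, including $1$. The module $\K/R$ contains $\bigoplus_g g\,(F/\Q A)$. Define an $R$-linear map on this submodule by $gd\mapsto g\,\delta(d)$, and use injectivity to extend it to $\omega\colon\K/R\to N$.

Suppose the lemma fails. Choose $y,y'\in P_n$ with nonzero components $\alpha v^+\in U^+$ and $\beta v^-\in U^-$, respectively. Write $\alpha=\sum g\alpha_g$ and $\beta=\sum g\beta_g$ with coefficients in $\Q A$. After translating $y$ and $y'$ by elements of $\Gamma$, we may assume that $\alpha_1\notin\q$ and $\bar\beta_1\notin\q$.

The map $\omega(\Bl(\,\cdot\,,y'))$ is $R$-linear, so it depends only on the $U^+$ component. Lemma~\ref{lem:satellite}(1) and \eqref{eq:hyperbolic} give
\[
\omega(\Bl(y,y'))=\alpha\,\omega\Bigl(\frac{c}{a-\lambda}\,\bar\beta\Bigr)
=\alpha\sum_g g^{-1}\delta\Bigl(\frac{c\,g\bar\beta_gg^{-1}}{gag^{-1}-\lambda}\Bigr)
=\alpha\,\delta\Bigl(\frac{c\,\bar\beta_1}{a-\lambda}\Bigr).
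\]
The last equality holds because $gag^{-1}-\lambda\notin\q$ for $g\notin A$. The value of this function at $1\in\Gamma$ is $c\,\alpha_1\bar\beta_1/(a-\lambda)$, which is nonzero in $F/\cO$. This contradicts the isotropy of $P_n$.
\end{proof}

Choose signs $\epsilon_i$ such that the projection onto $U_i^{\epsilon_i}$ kills $P_n$. Apply Proposition~\ref{prop:residue} to the pairs $(a_i,\lambda_i^{\epsilon_i})$ to obtain $N_i$, $e_i$ and $\Theta$. Let $\psi_i\colon H_1(M;R)\to N_i$ be this projection followed by the map $v_i^{\epsilon_i}\mapsto e_i$. Since $\psi_i(P_n)=0$ and $N_i$ is injective, $\psi_i$ extends to $H_1(Z;R)$.

Injectivity also gives natural isomorphisms $H^1(X;N_i)\cong\Hom_R(H_1(X;R),N_i)$ for all subspaces $X\subset Z$. So the extensions define classes $x_i\in H^1(Z;N_i)$. Put
\[
\Omega=\Theta_*(x_1\cup x_2\cup x_3)\in H^3(Z;\Bbbk).
\]
We evaluate $\Omega$ on the two sides of \eqref{eq:class}.

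\medskip
\emph{The left side.} By Lemma~\ref{lem:satellite}(2), $x_i$ restricts to zero on $M\setminus X(J_{p_i})$. These open sets for $i=1$ and $i=2$ cover $M$. Hence $x_1\cup x_2$ vanishes on $M$, and $\Omega[M]=0$.

\medskip
\emph{The right side.} Let $T_s$ be the torus of a nest other than the distinguished one. The module $H_1(T_s;R)$ is generated by lifts of its leaves, whose classes lie in $U'$. So $x_1$ vanishes on $T_s$, and $\Omega[T_s]=0$.

On the distinguished torus $T$ the coefficients are untwisted. Its basis \eqref{eq:leaves} represents the classes $\gamma_1$, $\gamma_2$ and $(\mu-1)\gamma_3$ in $H_1(M;R)$. We have $\psi_i(\gamma_i)=e_i$, and $\psi_i(\gamma_j)=0$ for $j\ne i$. Since $n\ge1$, the meridian $\mu$ does not lie in $A$. Therefore
\[
\Omega[T]=\pm\Theta\bigl(e_1,e_2,(\mu-1)e_3\bigr)=\mp1 .
\]

\medskip
These values contradict \eqref{eq:class}. It remains to prove Lemma~\ref{lem:axes}.

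\subsection{Analysis of the infection axes}
We prove Lemma~\ref{lem:axes} by induction on $k$. Let $Y_k'$ be the copy of $Y_k$ in the other nest, and let $b,b'\in A_k$ be the images of the meridians of $Y_k$ and $Y_k'$. For $k=0$, both are the generator $t$ of $\Gamma_0$. For $k\ge1$, they are the images of $\eta_{k-1}$ and its copy, so they satisfy (1)--(3) by induction.

The groups of $Y_k$ and $Y_k'$ map into the abelian group $A_k$, so Lemma~\ref{lem:satellite}(1) applies to each. The classes $x,x'\in H_1(M;\Q\Gamma_k)$ of $\zeta,\zeta'$ thus satisfy
\[
\Bl(x,x)=f(b),\qquad\Bl(x',x')=\pm f(b'),
\]
where $f=u/\Delta$ and $u\in\Q[t^{\pm1}]$ is prime to $\Delta$ by \eqref{eq:aniso}. The group $A_{k+1}$ embeds in $H_1(Z;\Q\Gamma_k)$. Under this embedding, $a$ and $a'$ are the images of $x$ and $x'$, and conjugation is the action of $\Gamma_k$.

The roots of $\Delta$ are $\nu^{\pm1}$, where $\nu=(3+\sqrt5)/2$. Since $A_k$ is countable and torsion-free, there is an injective homomorphism $\chi\colon A_k\to\mathbb R_{>0}$ with $\chi(b)=\nu$. Extend it to a ring homomorphism $\Q A_k\to\mathbb R$.

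(1) The map $\chi$ kills $\Delta(b)$ but not $u(b)$, so $f(b)\notin\Q\Gamma_k$. Since $P_k$ is isotropic, $x\notin P_k$, and so $a\ne1$. The same argument applies to $a'$.

(2) Suppose $(g\mp1)x\in P_k$ with $g\in\Gamma_k$. We must show that $g=1$. Isotropy gives
\[
(g\mp1)\,f(b)\,(g^{-1}\mp1)\in\Q\Gamma_k .
\]
If $g\notin A_k$, then $g$, $1$ and $g^{-1}$ lie in distinct cosets, since $\Gamma_k/A_k$ is torsion-free. The part of this expression in the coset of $g$ is then $\mp gf(b)$, which is not in $\Q\Gamma_k$. So $g\in A_k$. Multiplying by $\Delta(b)$ and applying $\chi$ gives $\chi(g)=\pm1$. Hence $g=1$.

(3) Suppose $gx'\mp x\in P_k$ with $g\in\Gamma_k$. First let $k=0$. Since the index $1$ has no partner, the other nest lies in the first summand, and $x'=\tau x$. As $P_0\cap\A^1=0$, we get $x=\pm g\tau x$. Then $\Bl(x,x)=\Bl(\tau x,\tau x)$, contrary to \eqref{eq:aniso}.

Now let $k\ge1$. Then $Y_k$ and $Y_k'$ are disjoint, so $x$ and $x'$ are orthogonal. Isotropy gives $f(b)\pm f(gb'g^{-1})\in\Q A_k$. Multiply by $\Delta(b)\Delta(gb'g^{-1})$ and apply $\chi$. We find that $\chi(gb'g^{-1})$ is a root of $\Delta$. Hence $gb'g^{-1}=b^{\pm1}$, contrary to the inductive hypothesis.

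This completes the proofs of Lemma~\ref{lem:axes}, Theorem~\ref{thm:matching} and Theorem~\ref{thm:A}.\qed

\section{Proof of Theorem~\ref{thm:B}}\label{sec:B}

We need negatively amphichiral knots $K_1,K_2,\ldots\in\G_h$ such that no nonempty sum of distinct ones lies in $\F_{h-1.5}$. For $h\notin\Z$ they are given by Theorem~\ref{thm:A} with $n=h-2.5$. For integers $h\ge4$ they are constructed in \cite[Theorem 1 and Section 4]{Jang}. For $h=3$ we combine Livingston's method \cite{Liv} with the infection knots of Cochran--Teichner and Horn.

There is a knot $J$ with the following two properties (\cite[Theorem 3.8]{CT} and \cite{Horn}; it is the knot $P_1$ of \cite[Section 3]{Jang}). First, the Levine--Tristram signature $\sigma_J(e^{i\theta})$ is $0$ for $|\theta|<\pi/3$ and $2$ for $\pi/3<|\theta|\le\pi$. Second, infecting a slice knot by sums of copies of $J$ or of its mirror image, along axes bounding punctured tori as in Section~\ref{sec:construction}, gives a knot in $\G_3$.

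Let $S$ be the knot $8_3$. It has an involution $\tau$ of the same kind as $E$, and its double branched cover has first homology $\Z_{17}$. Choose an axis $\eta$, in a ball disjoint from its $\tau$-image, whose lift $\tilde\eta$ generates this group. A lift of $\tau$ negates the linking form, so it acts as multiplication by $\pm4$. Infect $S$ along $\eta$ by the sum of $d$ copies of $J$, and symmetrically along $\tau\eta$. Let $K(d)$ be the connected sum of the result with $S$. It is negatively amphichiral and lies in $\G_3$.

Fix a knot $L$, and suppose $K(d)\#L\in\F_{1.5}$. By \cite[Section 9]{COT}, the linking form of its double branched cover has a metabolizer such that the Casson--Gordon signature \cite{CG} vanishes for each character of prime power order that kills the metabolizer. The class $\tilde\eta$ has nonzero self-linking, so it does not lie in the metabolizer. Hence one such character $\chi$, of order a power of $17$, sends $\tilde\eta$ to $z=e^{2\pi i/17}$.

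By the satellite formula \cite{Lit}, the Casson--Gordon signature for $\chi$ differs from the corresponding signature of $S\#S\#L$ by
\[
\pm2d\bigl(\sigma_J(z)-\sigma_J(z^4)\bigr)=\mp4d .
\]
The signatures of $S\#S\#L$ take finitely many values, independent of $d$. So $K(d)\#L\notin\F_{1.5}$ for all large $d$. Choose $K_r=K(d_r)$ inductively, with $d_r$ large enough for each of the finitely many sums $L$ of subsets of $\{K_1,\dots,K_{r-1}\}$. These knots have the required property.\qed

\end{document}
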